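\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{mathtools,amssymb}
\usepackage[margin=1.12in]{geometry}
\usepackage{enumitem}
\usepackage{cite}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\BB}{\mathbb B}
\newcommand{\sph}{\mathbb S^2}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ep}{\varepsilon}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\sing}{\operatorname{sing}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\bD}{\mathbf D}
\newcommand{\be}{\mathbf e}
\newcommand{\fm}{\mathfrak m}
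\newcommand{\norm}[1]{\lVert#1\rVert}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=2em}
\allowdisplaybreaks[1]
\title[Singular at every boundary point]{Stationary harmonic maps into the round sphere that are singular at every boundary point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
A stationary harmonic map is smooth in the interior of its domain outside a set of zero codimension-two measure. We show that no partial regularity holds at the boundary, even for the Euclidean ball, the round sphere and analytic data. We construct stationary harmonic maps from $B^3$ to $\mathbb S^2$ with arbitrarily small energy and real-analytic boundary values that are discontinuous at every boundary point. Their interior singular set is discrete. The main ingredient is a unique continuation theorem for lines of concentration.
\end{abstract}
\maketitle

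\section{Introduction}

Let $\Omega$ be an $n$-dimensional domain and $N$ a compact Riemannian manifold. A map $u\in W^{1,2}(\Omega,N)$ is weakly harmonic if it is critical for
\[
E(u)=\frac12\int_\Omega|\nabla u|^2
\]
under variations in the target. It is \emph{stationary} if it is critical under compactly supported variations of the domain as well. Weakly harmonic maps are smooth when $n=2$, by H\'elein~\cite{Helein}. When $n=3$ they can be discontinuous everywhere, by Rivi\`ere~\cite{Riviere}.

For energy minimizers the size of the singular set is understood. Schoen and Uhlenbeck proved that it has dimension at most $n-3$~\cite{SU82}, and that it stays away from the boundary when the boundary values are smooth~\cite{SU83}. For stationary maps, Evans~\cite{Evans} and Bethuel~\cite{Bethuel} proved
\begin{equation}\label{eq:EB}
\cH^{n-2}(\sing u\cap\Omega)=0.
\end{equation}
The difference between the two theories comes from harmonic two-spheres that concentrate along sets of codimension two; see Lin~\cite{Lin} and Naber and Valtorta~\cite{NV}.

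It was long conjectured that stationary maps also satisfy the bound $n-3$. Jiang, Li and Yu~\cite{JLY} recently disproved this with examples whose singular set has dimension $n-2$. Their target metric is adapted to the singular set and is built from flat functions. They leave open what can happen for a round or real-analytic target.

Less is known at the boundary. Wang~\cite{Wang} extended \eqref{eq:EB} to $\overline\Omega$ under the additional hypothesis of a boundary monotonicity inequality. Scheven~\cite{Scheven} treated maps that are critical under a larger class of variations. Some boundary singularities do occur: Poon~\cite{Poon} found harmonic maps $B^3\to\sph$, equal to the identity on $\partial B^3$, that are singular at a single boundary point. As far as we know, it has remained open whether stationarity alone gives any bound on the boundary singular set. We show that it gives none, in the most classical setting of the theory.

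Our construction uses the relaxed energy of Bethuel, Brezis and Coron~\cite{BBC} and of Giaquinta, Modica and Sou\v cek~\cite{GMS89}, which grew out of the dipoles of Brezis, Coron and Lieb~\cite{BCL}. This functional is a standard source of singular weakly harmonic maps~\cite{HLP,Poon,Riviere}. Its minimizers consist of a map together with a one-dimensional current, and in general only the sum of their stress tensors is known to be divergence free. By~\cite{GMS89}, the map is smooth off a set of locally finite length. Finer results in axially symmetric classes are due to Hardt, Lin and Poon~\cite{HLP}, Martinazzi~\cite{Martinazzi}, and Dai, Wang and Wang~\cite{DWW}. Our examples have no symmetry, and most of the paper is spent proving that the map is stationary by itself.

\subsection{Main results}
Let $\BB\subset\R^3$ be the open Euclidean unit ball and $\sph$ the round unit sphere.

\begin{theorem}\label{thm:main}
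For every $\ep>0$ there are a real-analytic map $\varphi:\partial\BB\to\sph$ and a map $u\in W^{1,2}(\BB,\sph)$ with trace $\varphi$ such that:
\begin{enumerate}
\item $u$ is weakly harmonic and stationary, and $E(u)<\ep$;
\item $u$ is real analytic outside a discrete subset of $\BB$;
\item for every $Y\in\partial\BB$ and $r>0$, the essential range of $u$ on $\BB\cap B_r(Y)$ is all of $\sph$.
\end{enumerate}
In particular, $u$ is discontinuous at every boundary point. The map $\varphi$ can be taken arbitrarily close to a constant in $C^\infty$.
\end{theorem}

\begin{corollary}\label{cor:main}
For all $n\ge3$ and $d\ge2$, there is a stationary harmonic map from the flat manifold $\BB\times\mathbb T^{n-3}$ to the round sphere $\mathbb S^d$, with finite energy and real-analytic boundary values, whose singular set contains the whole boundary. This singular set has codimension one.
\end{corollary}

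Thus the monotonicity hypothesis in~\cite{Wang} cannot be dropped, and there is no small-energy regularity theorem at the boundary. We do not decide whether the \emph{interior} singular set of every stationary map from a Euclidean domain to a round sphere has codimension three.

\subsection{Outline of the construction}
On a strictly convex boundary there are short chords near every point. We place a thin bubble along each chord of a dense family with summable lengths.

\smallskip
\noindent\emph{The minimization problem.}
We prescribe opposite topological charges at the ends of each chord and minimize the relaxed energy. The flux between two charges is carried either by the map or by a current $\ell$, which represents a bubble of zero width. The charges lie on the boundary, so they exert no force in the interior. The map is stationary if $\ell$ consists of straight lines with no interior endpoints.

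\smallskip
\noindent\emph{Adding a dipole.}
As in~\cite{Riviere}, the dipoles are added one at a time. A monotonicity formula that counts the charges keeps all densities below that of a double line. A strict energy inequality shows that the new flux cannot be carried by $\ell$ alone. The map therefore covers the sphere near the new chord. This is Proposition~\ref{prop:step}.

\smallskip
\noindent\emph{The continuation theorem.}
Theorem~\ref{thm:cont} says that, below the density of a double line, the points where a bubble has zero width are isolated or fill a line. We compare the minimizer with a smooth harmonic map plus a line. In a blow-up, the dipole moment $\gamma$ of the bubble solves $-\gamma''=\alpha$ between two points of zero width, where $\alpha$ is the antiholomorphic derivative of the smooth map. This forces vanishing to infinite order at a nonisolated point. The tail of a bubble of width $m$ has inertia of order $\log(1/m)$, so a very thin bubble responds weakly to $\alpha$. That logarithm absorbs the loss in a Carleman estimate and gives unique continuation.

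Several tools have familiar models. The monotonicity formula resembles that of Ekholm, White and Wienholtz~\cite{EWW}, and the generic uniqueness argument that of Almgren and Lieb~\cite{AL}. Blow-up relative to a cylindrical cone follows Simon~\cite{Simon}. The competitors use Struwe's flow~\cite{Struwe} and an inequality of Topping~\cite{Topping}. The Carleman estimate uses power weights as in Aronszajn~\cite{Aronszajn}, and a norm built from the symbol as in Haberman and Tataru~\cite{HT}.

Section~\ref{sec:reduction} sets up the minimization problem and proves the inductive step. Section~\ref{sec:linear} carries out the blow-up. Section~\ref{sec:cont} proves the continuation theorem, and Section~\ref{sec:main} the main results.

\section{Reduction to a minimization problem}\label{sec:reduction}
In this section we state the continuation theorem and deduce the inductive step from it. For $\Omega\subset\R^3$ and $u\in W^{1,2}(\Omega,\sph)$, put
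\[
D(u)=(u\cdot\partial_2u\times\partial_3u,\ u\cdot\partial_3u\times\partial_1u,\ u\cdot\partial_1u\times\partial_2u).
\]
If $\ell$ is a finite $\R^3$-valued measure, the flux and the energy of $T=(u,\ell)$ are
\[
\bD_T=D(u)\dd X+\ell,\qquad \mu_T=\tfrac12|\nabla u|^2\dd X+|\ell|.
\]
They satisfy $|\bD_T|\le\mu_T$. We call $T$ a \emph{pair} if $\Div\bD_T=0$. It is \emph{integral} if $\ell/4\pi$ is an integer rectifiable current. An integral pair is \emph{minimizing} if no pair, integral or not, that agrees with it outside a compact set has less energy. Its density is
\[
\Theta_T(X)=\lim_{r\downarrow0}r^{-1}\mu_T(B_r(X)).
\]
A line of multiplicity one has density $8\pi$.

Given an oriented line $Z$ with direction $\be$, we use positively oriented coordinates $X=(x,z)\in\C\times\R$ with $Z=\{x=0\}$, and write
\[
\psi(u)=\partial_1u+u\times\partial_2u.
\]
This vanishes where $u$ is holomorphic in $x$.

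\begin{theorem}\label{thm:cont}
Let $T=(u,\ell)$ be a minimizing pair with $\Theta_T(X_0)<16\pi$. In a neighborhood of $X_0$, one of the following holds:
\begin{enumerate}
\item $\ell=0$, and $u$ is analytic except possibly at $X_0$;
\item $u$ is analytic, and there is an oriented line $Z\ni X_0$ with $\ell=4\pi\be\,\cH^1\llcorner Z$ and $\psi(u)=0$ on $Z$.
\end{enumerate}
\end{theorem}

Fix $p=(0,0,1)$. Let $\mathcal A$ be a small ball about $0$ in the separable Banach space of $\mathfrak{so}(3)$-valued power series $A=\sum a_\beta X^\beta$, normed by $\sum|a_\beta|2^{|\beta|}$. The boundary values will be $e^Ap$.

A \emph{dipole} is a measure $4\pi(\delta_{Q^+}-\delta_{Q^-})$ with poles $Q^\pm\in\partial\BB$. It is the divergence of $4\pi$ times the chord from $Q^+$ to $Q^-$. Let $\Sigma$ be the set of sums of dipoles with $\sum|Q_i^+-Q_i^-|<\infty$. The distance between $\sigma,\sigma'\in\Sigma$ is the least mass of a measure on $\overline\BB$ with divergence $\sigma-\sigma'$.

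For $(A,\sigma)\in\mathcal A\times\Sigma$, consider all $S=(f,\ell)$ with $f\in W^{1,2}_{\rm loc}(\R^3,\sph)$ and
\[
f=p\ \text{ outside }\BB,\qquad \operatorname{supp}\ell\subset\overline\BB,\qquad \Div\bD_S=\sigma\ \text{ in }\R^3.
\]
A \emph{minimizer for $(A,\sigma)$} is one that minimizes
\[
F_A(S)=\frac12\int_\BB|\nabla(e^Af)|^2+|\ell|(\overline\BB).
\]
We denote the minimum by $\cG(A,\sigma)$. If $\sigma$ is a finite sum, or if $B_r(X)\subset\BB$, put
\[
\Theta^*_S(X,r)=\frac{\mu_S(B_r(X))}r+4\pi\sum_Q\Bigl(1-\frac{|Q-X|}r\Bigr)_+,\qquad
\Theta^*_S(X)=\lim_{r\downarrow0}\Theta^*_S(X,r),
\]
where $Q$ runs over the poles. We call $(A,\sigma)$ \emph{good} if $\sigma$ is a finite sum, $e^Ap$ is not constant on $\partial\BB$, and every minimizer has $\Theta_S^*<16\pi$ on $\overline\BB$.

\begin{proposition}\label{prop:step}
Let $(A,\sigma)$ be good. Let $\cU\subset\R^3$ be an open set meeting $\partial\BB$, and let $\cV\subset\sph$ be open and nonempty. Arbitrarily near $(A,\sigma)$ there is a good $(A',\sigma')$, with $\sigma'-\sigma$ a single dipole, all of whose minimizers satisfy
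\begin{equation}\label{eq:visit}
|\{X\in\cU:f(X)\in\cV\}|>0.
\end{equation}
\end{proposition}

\subsection{Minimizing pairs}
We use the slicing theory of Cartesian currents~\cite{GMS98}. On almost every member of a family of parallel planes or concentric spheres, $u$ restricts to a $W^{1,2}$ map. The normal trace of $\bD_T$ there is the Jacobian of this map plus a measure, the slice of $\ell$. For an integral pair, that measure is a finite sum of atoms with weights in $4\pi\Z$. Two pairs can be glued along a common slice.

If $R$ is a $C^2$ map into $SO(3)$, then $D(Ru)-D(u)$ is a curl. Hence $RT=(Ru,\ell)$ is a pair whenever $T$ is.

Let $T$ be minimizing, and write $\ell=\vec\ell\,|\ell|$. Variation by rotations shows that $u$ is weakly harmonic. Variation of the domain gives
\begin{equation}\label{eq:stress}
\Div\Bigl(\bigl(\tfrac12|\nabla u|^2I-(\nabla u)^T\nabla u\bigr)\dd X+\vec\ell\otimes\vec\ell\,|\ell|\Bigr)=0.
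\end{equation}
Testing with radial fields yields, for concentric balls,
\begin{equation}\label{eq:mono}
\frac{\mu_T(B_R)}R-\frac{\mu_T(B_r)}r=\int_{B_R\setminus B_r}\frac{|\partial_ru|^2\dd X+|\vec\ell^{\,\perp}|^2\dd|\ell|}{|X|},
\end{equation}
where $\perp$ denotes the nonradial part. Thus $\Theta_T$ exists and is upper semicontinuous. It is at least $8\pi$ at $|\ell|$-almost every point. Small energy therefore forces $\ell=0$ in a smaller ball, and Evans' theorem~\cite{Evans} applies there:
\begin{equation}\label{eq:epsreg}
\mu_T(B_r)\le\ep_0r\quad\Longrightarrow\quad \ell=0,\ \ u\text{ is analytic},\ \ r^2|\nabla u|^2\le C\mu_T(B_r)/r\ \text{ in }B_{r/4}.
\end{equation}

\begin{lemma}\label{lem:line}
Let $T_j$ be minimizing pairs in a ball centered on $Z$, and suppose $\mu_{T_j}\rightharpoonup\mu$ with $\mu$ supported on $Z$. Along a subsequence, $u_j$ converges to a constant smoothly off $Z$, and for some $k\in\Z$,
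\[
\bD_{T_j}\rightharpoonup4\pi k\be\,\cH^1\llcorner Z,\qquad \mu=4\pi|k|\,\cH^1\llcorner Z.
\]
\end{lemma}
\begin{proof}
Convergence to a constant, say $p$, follows from \eqref{eq:epsreg}. The limit flux is divergence free and supported on $Z$, so it has the stated form. On a slice, $k$ is a degree plus a sum of integer weights. Also $\mu\ge4\pi|k|\cH^1\llcorner Z$.

For almost all $z_1<z_2$, the two slices of $T_j$ have bounded energy along a subsequence. Given $\eta>0$, write $T_j=R_jS_j$ near this part of $Z$, with $R_j\to I$ in $C^2$ and $S_j=(p,0)$ for $|x|\ge\eta$. Between the slices, replace $S_j$ by the cones of height $\eta$ over them, with vertices on $Z$, joined by a segment of multiplicity $k$. Minimality gives
\[
\mu(\{z_1<z<z_2\})\le4\pi|k|(z_2-z_1)+C\eta.
\]
Let $\eta\downarrow0$.
\end{proof}

\begin{lemma}\label{lem:cone}
Let $T$ be minimizing, $X_j\to X_0$, $\Theta_T(X_j)=\Theta_T(X_0)$, and $r_j\to0$. Rescale $T$ about $X_j$ by $r_j$. Every limit $\mu$ of the energy measures is a cone with $\mu(B_r)=\Theta_T(X_0)r$. Moreover, $\Theta_T(X_0)\in8\pi\Z$.
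\end{lemma}
\begin{proof}
The right side of \eqref{eq:mono} tends to zero on each rescaled annulus. Testing \eqref{eq:stress} with $\chi(|X|)\zeta(X/|X|)X$ then gives $\int\zeta(\chi+|X|\chi')\dd\mu=0$. Thus $\mu$ is a cone.

By \eqref{eq:epsreg}, the maps converge smoothly off finitely many rays to a map $\omega(X/|X|)$. By~\cite{SaU}, $\omega$ extends to a harmonic map $\sph\to\sph$. Its energy is $4\pi|d|$, where $d$ is its degree. Apply Lemma~\ref{lem:line} to a diagonal sequence of blow-ups at a point of each ray. It shows that the ray carries outward flux $4\pi k_i$ and weight $4\pi|k_i|$, with $k_i\in\Z$. The total flux through a sphere is zero, so $d+\sum k_i=0$. Hence $\Theta_T(X_0)=4\pi(|d|+\sum|k_i|)\in8\pi\Z$.
\end{proof}

\subsection{Compactness and monotonicity up to the boundary}

\begin{lemma}\label{lem:compact}
Minimizers exist. If $(f,\ell)$ is one, there is an integral minimizer $(f,\ell')$, and $(e^Af,\ell')$ is a minimizing pair in $\BB$. If $S_j$ are minimizers for $(A_j,\sigma_j)\to(A,\sigma)$, then along a subsequence $f_j\to f$ in $L^2$ and $\mu_{S_j}\rightharpoonup\mu_S$, where $S=(f,\ell)$ is a minimizer for $(A,\sigma)$.
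\end{lemma}
\begin{proof}
For a sequence with bounded energy, take weak limits $f$, $\bD$, $\mu$ of $f_j$, $\bD_{S_j}$, $\mu_{S_j}$, and put $\ell=\bD-D(f)\dd X$. For a continuous field $\zeta$ with $|\zeta|\le1$, the integrand $\frac12|\nabla f|^2-D(f)\cdot\zeta$ is a nonnegative quadratic form in $\nabla f$. Its weighted integrals are therefore lower semicontinuous, as in~\cite{BBC}. This gives $\frac12|\nabla f|^2\dd X+\zeta\cdot\ell\le\mu$ for all such $\zeta$, so $\mu_S\le\mu$.

The difference $F_A(S)-\mu_S(\R^3)$ is affine in $\nabla f$ and passes to the limit. Existence follows. The function $\cG$ is locally Lipschitz in $A$ and $1$-Lipschitz in $\sigma$. Hence a limit of minimizers is a minimizer, no mass is lost, and $\mu=\mu_S$.

Finally, $\Div\ell/4\pi$ bounds an integer rectifiable current of finite mass. The least mass of such a current is attained and equals the least mass of a real one; see~\cite{Federer} and~\cite[Vol.~II, Chapter~4]{GMS98}. Projection onto $\overline\BB$ gives $\ell'$.
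\end{proof}

\begin{lemma}\label{lem:usc}
For a minimizer $S$ and $X\in\overline\BB$, the function $e^{2r}(\Theta_S^*(X,r)+C)$ is nondecreasing for those $r<1$ at which it is defined. In the situation of Lemma~\ref{lem:compact}, let $X_j\to X$ in $\overline\BB$. Then
\[
\limsup_j\Theta^*_{S_j}(X_j)\le\Theta^*_S(X)
\]
if $X\in\BB$, or if $\sigma_j=\sigma$ is finite. If $\sigma$ is finite and $\sigma_j-\sigma$ is one dipole whose poles tend to $Y$, the same inequality holds, with $8\pi$ added on the right when $X=Y$.
\end{lemma}
\begin{proof}
Put $\mu(r)=\mu_S(B_r(X))$. In $B_r(X)$, replace $S$ by the cone over its slice, together with segments joining $X$ to the poles in the ball. This is allowed because $\overline\BB$ is convex. On $B_r(X)$, the functional $F_A$ differs from the energy $\mu$ by at most $r\mu+Cr^2$. So for almost every $r$,
\[
(1-r)\mu(r)\le(1+r)\Bigl(r\mu'(r)+4\pi\sum_{Q\in B_r(X)}|Q-X|\Bigr)+Cr^2.
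\]
This gives $\partial_r\Theta^*_S\ge-2\Theta^*_S-C$, and hence monotonicity. For the other assertions, pass to the limit at a fixed radius and then let the radius tend to zero. Each new pole contributes at most $4\pi$.
\end{proof}

At interior points, $\Theta^*_S$ is the density of $(e^Af,\ell)$.

\begin{lemma}\label{lem:unique}
Let $\sigma$ be finite. For every minimizer, $u=e^Af$ is analytic up to the boundary near $\cH^2$-almost every point of $\partial\BB$. For a dense set of $A\in\mathcal A$, all minimizers for $(A,\sigma)$ have the same $f$.
\end{lemma}
\begin{proof}
We may take the minimizer integral. Almost every $Y\in\partial\BB$ has $\Theta_S^*(Y)=0$. By Lemma~\ref{lem:usc}, the ratios $\mu_S(B_r(X))/r$ are then uniformly small for $X$ near $Y$ and small $r$. If $X$ has distance $d$ from $\partial\BB$, then $f=p$ on a fixed fraction of $B_{2d}(X)$. The Poincar\'e inequality and \eqref{eq:epsreg} show that $|f(X)-p|$ is small. A weakly harmonic map with values in a small ball is smooth up to the boundary~\cite{HKW}, and it is analytic there because the data are~\cite{Morrey}.

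The locally Lipschitz function $\cG(\cdot,\sigma)$ is G\^ateaux differentiable on a dense set~\cite[Chapter~6]{BL}. At such an $A$, it touches $F_\bullet(S)$ from below for every minimizer $S$. The derivative of $F_A(S)$ in $A$ is therefore the same for all minimizers. A variation of $A$ produces a variation $\omega\times u$ of $u$, and the corresponding derivative is
\[
\int_\BB\sum_i\partial_i\omega\cdot(u\times\partial_iu).
\]
The fields $\omega$ that occur are dense in $C^1(\overline\BB)$, and $\Div(u\times\nabla u)=0$. Hence two minimizers have the same normal derivative near a boundary point at which both are analytic. They coincide near that point, by uniqueness in the Cauchy--Kovalevskaya theorem. By \eqref{eq:epsreg}, both are analytic off a closed subset of $\BB$ of locally finite length. Such a set does not disconnect $\BB$, so the two maps agree.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:step}}
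\begin{proof}
By Lemmas~\ref{lem:compact} and~\ref{lem:usc}, goodness is open in $A$. After a small change of $A$, Lemma~\ref{lem:unique} lets us assume that all minimizers have the same $f$. Choose $Y\in\cU\cap\partial\BB$, not a pole, near which $u=e^Af$ is analytic up to the boundary. Shrink $\cU$ to a ball about $Y$ that contains no pole and on which $f$ is Lipschitz.

\emph{A collapsing map.} There are $r>0$ and a smooth $1$-Lipschitz map $\Phi:\overline\BB\to\overline\BB$ that is constant on $\overline\BB\cap B_r(Y)$ and is the identity near $\overline\BB\setminus\cU$. To see this, take $\varrho<2$ close to $2$, and a smooth $g$ with $g(s)=s$ for $s\le\varrho$ and $0<g'(s)<1$ for $s>\varrho$. The map
\[
X\longmapsto-Y+g(|X+Y|)\frac{X+Y}{|X+Y|}
\]
is $1$-Lipschitz, preserves $\overline\BB$, and is a strict contraction on a ball about $Y$. Precompose it with a radial map of that ball that collapses a much smaller ball to $Y$ and has Lipschitz constant close to one.

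For a minimizer $(f,\ell)$ we have $\Div\ell=0$ in $\cU$. So $\Phi_\#\ell$ has the same divergence as $\ell$, and its mass is smaller by at least $|\ell|(B_r(Y))$. Thus $\ell=0$ in $B_r(Y)$, and $\Theta_S^*(Y)=0$ for every minimizer.

\emph{Choice of the chord.} The map $u$ is not constant near $Y$, by analyticity and because its trace is not constant. If $\psi(u)$ vanishes on a chord for both orientations, so do the derivatives of $u$ orthogonal to the chord. Through each interior point near $Y$ there is an open set of directions of short chords. Hence there are oriented chords, with endpoints $Q^\pm$ arbitrarily near $Y$, on which $\psi(u)\not\equiv0$.

Take such a chord in $B_{r/4}(Y)$, and put $\sigma'=\sigma+4\pi(\delta_{Q^+}-\delta_{Q^-})$. By Lemma~\ref{lem:usc}, $(A,\sigma')$ is good when the poles are close enough to $Y$. Moreover,
\begin{equation}\label{eq:strict}
\cG(A,\sigma')<\cG(A,\sigma)+4\pi|Q^+-Q^-|.
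\end{equation}
Otherwise, adding the chord to an integral minimizer for $(A,\sigma)$ would give an integral minimizer for $(A,\sigma')$. Theorem~\ref{thm:cont} would then give $\psi(u)=0$ on the chord.

\emph{The map visits $\cV$.} Suppose a minimizer $(f',\ell')$ for $(A,\sigma')$ violates \eqref{eq:visit}. The area form is exact near $\sph\setminus\cV$, so $D(f')$ is a curl in $\cU$. Hence $\Div\ell'=\sigma'-\sigma$ in $\cU$. Testing with smooth approximations of $(|Q^+-Q^-|-|X-Q^+|)_+$ gives
\[
|\ell'|(B_r(Y))\ge4\pi|Q^+-Q^-|.
\]
Since $\Phi(Q^+)=\Phi(Q^-)$, we may use $(f',\Phi_\#\ell')$ as a competitor for $(A,\sigma)$. Therefore $\cG(A,\sigma)\le\cG(A,\sigma')-4\pi|Q^+-Q^-|$, contrary to \eqref{eq:strict}.
\end{proof}

\section{Linearization along a line}\label{sec:linear}
In this section we describe minimizing pairs that are close to a smooth harmonic map plus a multiple of the oriented line $Z$. Put $\Psi(u)=(\psi(u),\partial_zu)$. The \emph{excess} of a pair is the nonnegative measure
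\[
\cE_T=\mu_T-\bD_T\cdot\be=\tfrac12|\Psi(u)|^2\dd X+\tfrac12|\vec\ell-\be|^2|\ell|.
\]
A compactly supported change of a pair changes its total energy and its total excess by the same amount. For a ball $B$ of radius $r$ centered on $Z$ and a $C^1$ map $v:B\to\R^3$, define
\begin{multline*}
M(v,B)^2=\frac1r\int_B\Bigl(|\Psi(u)-\Psi(v)|^2\dd X+|\vec\ell-\be|^2\dd|\ell|\Bigr)\\
+\frac1{r^3}\int_B\Bigl(|u-v|^2\dd X+|x|^2|\nabla(u-v)|^2\dd X+|x|^2\dd|\ell|\Bigr).
\end{multline*}
All $C^l$ norms on a ball are taken after rescaling it to unit size. On $C^1$-bounded sets, $M(v,B)$ is Lipschitz in $v$.

Fix a small $\kappa_0>0$. A smooth harmonic map $v:B\to\sph$ is \emph{admissible} if $r|\nabla v|\le\kappa_0$. Let $M(B)$ be the minimum of $M(v,B)$ over admissible $v$. We write $\Pi(y)=y/|y|$, and use three standard facts.
\begin{enumerate}[label=\textup{(E\arabic*)},leftmargin=3em]
\item There is $c_0>0$ such that admissible maps extend holomorphically, with uniform bounds, to the concentric complex ball of radius $2c_0r$. The difference of two of them is bounded there, and in $C^l(\frac34B)$, by $C_lr^{-3/2}$ times its $L^2(B)$ norm. These are the analytic interior estimates~\cite{Morrey} for the equation and for the linear system satisfied by the difference.
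\item If $\tilde v:B\to\sph$ has $r|\nabla\tilde v|\le\kappa_0/2$ and small tension $t$, there is an admissible $v$ with $\norm{v-\tilde v}_{C^1(B)}\le Cr^2\sup|t|$. One solves the Dirichlet problem by contraction in a chart.
\item If $v$ is admissible and $M(v,B)$ is small in terms of $\eta$, then $\ell=0$ and $\norm{u-v}_{C^3}\le C_\eta M(v,B)$ on $(1-\eta)B\cap\{|x|\ge\eta r\}$. This follows from \eqref{eq:epsreg} and linear estimates for $u-v$.
\end{enumerate}
Put $\phi(m)=m\sqrt{\log(1/m)}$, and identify $p^\perp$ with $\C$.

\begin{proposition}\label{prop:blow}
Let $T_j$ be minimizing pairs in $B_L$ with bounded energies. Let $v_j\to p$ in $C^1(B_L)$ be harmonic maps, and let $m_j\to0$ be positive numbers with
\[
M(v_j,B_L)=O(m_j),\qquad \sup_{Z\cap B_L}|\psi(v_j)|=O(\phi(m_j)).
\]
Along a subsequence, $\sqrt{2\pi}\,\psi(v_j)|_Z/\phi(m_j)$ converges weakly$^*$ to a function $\alpha:(-L,L)\to\C$. There are a Radon measure $\nu\ge0$ and $W^{1,2}_{\rm loc}$ functions $\rho\ge0$ and $\gamma$ on $(-L,L)$ with the following properties, in which $C$ is universal.
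\begin{enumerate}
\item $\frac12\rho'^2\dd z\le\nu$, $\ \frac12|\gamma'|^2\dd z\le\nu$, and $|\gamma|\le C\rho$.
\item Let $z_1<t_1\le t_2<z_2$ and $\tilde\gamma\in W_0^{1,2}((t_1,t_2),\C)$. If $t_1<t_2$, assume $\Theta_{T_j}(0)>0$. Then
\begin{multline*}
\nu([z_1,z_2])-\int_{t_1}^{t_2}\alpha\cdot\gamma\le\int_{t_1}^{t_2}\Bigl(\tfrac12|\tilde\gamma'|^2-\alpha\cdot\tilde\gamma\Bigr)+\frac{\rho(z_1)^2}{2(t_1-z_1)}+\frac{\rho(z_2)^2}{2(z_2-t_2)}\\
+C\norm\alpha_\infty(t_1-z_1+z_2-t_2)\max_{[z_1,z_2]}\rho.
\end{multline*}
\item For $B=B_r((0,t))\Subset B_L$, put
\[
W(t,r)^2=r^{-1}\nu([t-r,t+r])+r^{-3}\int_{t-r}^{t+r}\rho^2.
\]
There are admissible $v_j'$ on $B$ with $\norm{v_j'-v_j}_{C^1}=O(m_j)$ and $\limsup M(v_j',B)/m_j\le CW(t,r)$. For any admissible $w_j$ on $B$,
\[
W(t,r/2)\le C\liminf\frac{M(w_j,B)}{m_j},\qquad
\int_{t-r/2}^{t+r/2}|\gamma|^2\le\liminf\frac1{m_j^2}\int_B|u_j-w_j|^2.
\]
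\end{enumerate}
\end{proposition}

Here $\nu$ is the limiting excess, $\rho$ the width of the bubbles, and $\gamma$ their dipole moment. In the proof we drop the index $j$ and write $\Lambda=\log(1/m)$. We use radii $\eta=\eta_j\to0$ with $\eta\ge\Lambda^{-1/4}$.

\subsection{Thin pairs}
A sequence of pairs $S=(f,\ell)$ on $\C\times J$, with $J$ a bounded interval, is \emph{thin} if
\[
S=(p,0)\ \text{ for }|x|\ge3\eta,\qquad \cE_S(\C\times J)+\int|x|^2\dd\mu_S=O(m^2).
\]
Integration by parts on a slice gives
\begin{equation}\label{eq:hardy}
\int_\C|f-p|^2\le\int_\C|x|^2|\nabla_xf|^2.
\end{equation}
Let $I_S(z)$ be the integral of $|x|^2$ against the flux through the slice at height $z$. It is a $BV$ function, whose derivative is the projection to $J$ of $2x\cdot\bD_S^\perp$. Here $\bD^\perp_S$ is the horizontal part. Since $|\bD_S|\le\mu_S$, the densities with respect to $\mu_S$ satisfy $|\bD_S^\perp|^2\le2\cE_S\mu_S$. Thus, for $\zeta(z)\ge0$,
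\begin{equation}\label{eq:transport}
\Bigl(\int\zeta\dd|I_S'|\Bigr)^2\le8\int\zeta\dd\cE_S\int\zeta|x|^2\dd\mu_S,\qquad
0\le\int\zeta|x|^2\dd\mu_S-\int\zeta I_S\le9\eta^2\int\zeta\dd\cE_S.
\end{equation}

Write $g=f-p$. Let $h$ and $q$ be the components of $g$ and $g\times\partial_2g$ in $p^\perp=\C$. With $\mathcal N=\{m\Lambda^2<|x|<\Lambda^{-2}\}$ and $\Lambda_*=\log(1/(m\Lambda^4))\sim\Lambda$, define
\[
\gamma_S(z)=\frac1{m\sqrt{2\pi\Lambda_*}}\int_{\mathcal N}\frac{h(x,z)}{\bar x}\dd x.
\]
Since $\int_{\mathcal N}|x|^{-2}=2\pi\Lambda_*$, we have
\begin{equation}\label{eq:gamma}
m^2|\gamma_S|^2\le\int_\C|g|^2,\qquad m^2|\gamma_S'|^2\le\int_\C|\partial_zf|^2.
\end{equation}

\begin{lemma}\label{lem:dipole}
For a thin sequence, $\int_\C q\dd x=-m\sqrt{2\pi/\Lambda_*}\,\gamma_S+O(m\Lambda^{-2})$ in $L^1(J)$.
\end{lemma}
\begin{proof}
The component of $\psi(f)$ in $p^\perp$ is $2\partial_{\bar x}h+q$. Integrate it against the cutoff $\chi$ that equals $\Lambda_*^{-1}\log(\Lambda^{-2}/|x|)$ on $\mathcal N$, one inside, and zero outside. On $\mathcal N$ we have $2\partial_{\bar x}\chi=-1/(\Lambda_*\bar x)$. The errors are
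\[
\int\chi|\psi(f)|\le C\Lambda^{-2}m,\qquad
\int(1-\chi)|q|\le\frac1{m\Lambda^2}\int|x||g||\nabla g|\le C\Lambda^{-2}m.\qedhere
\]
\end{proof}

A slice is a map $f$ on $\C$ together with a measure $\vartheta$. Put $V(f)=\frac12\int_\C|\psi(f)|^2$. The next lemma makes a slice almost holomorphic at negligible cost.

\begin{lemma}\label{lem:relax}
Consider slices $(f,\vartheta)$ with bounded energy, equal to $(p,0)$ for $|x|\ge\eta$, and satisfying
\[
\vartheta\ge0,\qquad V(f)=O(m^2),\qquad I(f,\vartheta)=O(m^2).
\]
There are thin pairs on a layer of height $\eta$, with excess $o(m^2)$, that join $(f,\vartheta)$ to slices $(f',\vartheta')$ with $\vartheta'\ge0$ and $V(f')=o(m^2)$. Throughout the layer, $I=I(f,\vartheta)+o(m^2)$.
\end{lemma}
\begin{proof}
First rescale so that $\eta=1$, and give $\C\cup\{\infty\}$ the round metric. Let $U(t)$ be Struwe's harmonic map flow~\cite{Struwe} starting from $f$. For $t>0$ it is smooth apart from finitely many points. We have $V=E-4\pi\deg$. Topping's inequality~\cite{Topping} states that $V\le C\norm{\text{tension}}_{L^2}^2$ for maps $\sph\to\sph$ with $V$ below a universal constant. Between singular times $\frac{d}{dt}V=-\norm{\partial_tU}_{L^2}^2$, and at singular times $V$ does not increase. Hence, for some $c>0$,
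\begin{equation}\label{eq:flow}
V(U(t))\le Cm^2e^{-2ct},\qquad \int_0^\infty e^{ct}\norm{\partial_tU}_{L^2}^2\le Cm^2,\qquad \int_0^\infty\norm{\partial_tU}_{L^2}\le Cm.
\end{equation}
So $U(t)$ converges in $L^2$ to a holomorphic map $\omega$.

By the local energy inequality and \eqref{eq:flow}, the energy of $U(t)$ in $\{|x|\ge9/8\}$ is $O(m)$ for all $t$. The small-energy estimates of~\cite{Struwe} show that $U$ is smooth, with bounded gradient, for $|x|\ge5/4$. There $U-p$ solves a linear parabolic system with zero initial data and is $O(m)$ in $L^2$. Thus
\begin{equation}\label{eq:exterior}
\norm{U(t)-p}_{C^1(\{|x|\ge3/2\})}\le Cm
\end{equation}
in the round metric.

The flux lost at a singular point lies in $4\pi\Z$. It is at least $-Cm^2$, because the Jacobian is at least $-\frac12|\psi|^2$. It is therefore nonnegative. The flux lost as $t\to\infty$ is also nonnegative, since $V\to0$ and energy is lower semicontinuous. We continue these measures and $\vartheta$ parallel to $Z$, which adds no excess.

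Use $1-e^{-ct}$ as the height variable. Follow the flow by a rotation through an angle $O(m)$, after which $\omega(\infty)=p$. Then replace each map $U$ by $\Pi(p+\chi(U-p))$, where $\chi=1$ for $|x|\le2$ and $\chi=0$ for $|x|\ge3$. By \eqref{eq:flow} and \eqref{eq:exterior}, this gives a pair on a unit layer with excess $O(m^2)$. At the original scale its excess is $O(\eta m^2)$. By \eqref{eq:transport}, $I$ changes by $O(\eta m^2)$.

It remains to estimate $V(f')$. The bound on $I$ and \eqref{eq:exterior} give
\[
\int_\C\min(|x|,2\eta)^2|\nabla\omega|^2\le Cm^2.
\]
So $\omega$ has small energy outside the disk of radius $\Lambda m$, and is close to $p$ for $|x|\ge2\Lambda m$. Its stereographic coordinate there is $w=\sum_{l\ge1}c_lx^{-l}$. If $\mathsf E(r)=\int_{|x|>r}|w'|^2$, then $r^2\mathsf E(r)$ is nonincreasing, and $\int_{2\Lambda m}^{2\eta}r\mathsf E(r)\dd r\le Cm^2$. Therefore
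\[
V(f')\le C\mathsf E(2\eta)\le\frac{Cm^2}{\eta^2\Lambda}=o(m^2).\qedhere
\]
\end{proof}

\subsection{Proof of Proposition~\ref{prop:blow}}
\begin{proof}
\emph{Removing the harmonic part.}
By (E3), $(u-v)/m$ converges in $C^2_{\rm loc}$ off $Z$, along a subsequence, to a harmonic function $\xi$ with values in $p^\perp$. The bound on $M$ shows that $\xi$, $\partial_{\bar x}\xi$ and $\partial_z\xi$ are square integrable. A logarithmic cutoff shows that these are also the distributional derivatives across $Z$. Hence $\xi\in W^{1,2}_{\rm loc}(B_L)$. Since $Z$ has zero capacity, $\xi$ is harmonic in $B_L$.

On compact subsets, $\bar v=\Pi(v+m\xi)$ has tension $o(m)$, and $u-\bar v=o(m)$ in $C^2$ away from $Z$. Let $\eta\to0$ slowly enough. We can then interpolate to get a sphere-valued $\hat v$ with
\[
\hat v=\bar v\ \text{ for }|x|\le\eta/2,\qquad \hat v=u\ \text{ for }|x|\ge\eta,\qquad \hat v-\bar v=o(m)\ \text{ in }C^2_{\rm loc}.
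\]
Choose rotations $R\to I$ in $C^2_{\rm loc}$ with $Rp=\hat v$, and put $S=R^{-1}T$. For any sphere-valued $f$,
\begin{equation}\label{eq:frame}
\Psi(Rf)-\Psi(\hat v)=R\Psi(f)+o(1)|f-p|,\qquad \nabla(Rf-\hat v)=R\nabla f+o(1)|f-p|.
\end{equation}
Thus $S$, extended by $(p,0)$, is thin over every compact subinterval of $(-L,L)$. The flux through its slices is $4\pi k$, where $k\ge0$ is a bounded integer that we may take constant. If $\Theta_T(0)>0$, the energy does not tend to zero, so $k\ge1$.

\emph{The limits.}
Let $\nu$ be the limit of the projections of $m^{-2}\cE_S$ to the axis. By \eqref{eq:transport}, $m^{-2}I_S$ is locally bounded in $BV$. Its limit is nonnegative, and we call it $\rho^2$. In the limit, \eqref{eq:transport} shows that $\rho^2$ is absolutely continuous, with $|(\rho^2)'|^2\le8\rho^2\,d\nu/dz$. By \eqref{eq:gamma}, $\gamma_S$ converges locally uniformly to a function $\gamma$. Now (i) follows from \eqref{eq:hardy} and \eqref{eq:gamma}.

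\emph{The energy expansion.}
Let $S'$ be a thin sequence that agrees with $S$ outside $[z_1,z_2]$. For either sequence put $G=Rf-\hat v$, and let $\mathcal LG$ be the linearization of $\Psi$ at $\hat v$. Then
\[
\tfrac12|\Psi(Rf)|^2-\tfrac12|\Psi(\hat v)|^2=\tfrac12|\Psi(Rf)-\Psi(\hat v)|^2+\psi(\hat v)\cdot(G\times\partial_2G)+\Psi(\hat v)\cdot\mathcal LG.
\]
The first term on the right is handled by \eqref{eq:frame}.

Integrate the last term by parts; the boundary terms are the same for $S$ and $S'$. The tangential part of $\mathcal L^*\Psi(\hat v)$ is minus the tension of $\hat v$, which is $o(m)$. The normal part is $o(1)$, and $G\cdot\hat v=-|G|^2/2$. So this term contributes $o(m^2)$.

In the middle term, $R^{-1}\psi(\hat v)=a(z)+o(1)|x|$, where $a\perp p$ and $\sqrt{2\pi}\,a/\phi(m)\rightharpoonup\alpha$. Its integral is $\int a\cdot q+o(m^2)$. Lemma~\ref{lem:dipole} and the minimality of $T=RS$ now give, over $[z_1,z_2]$,
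\begin{equation}\label{eq:almostmin}
m^{-2}\cE_S-\int\alpha\cdot\gamma_S\le m^{-2}\cE_{S'}-\int\alpha\cdot\gamma_{S'}+o(1).
\end{equation}

\emph{The competitor.}
By continuity it suffices to prove (ii) for almost all $z_1,z_2$. By Fatou's lemma we may assume, along a further subsequence, that the two slices have excess $O(m^2)$ and that $m^{-2}I_S(z_i)\to\rho(z_i)^2$. A negative atom would contribute at least $8\pi$ to the excess of a slice, so there are none.

Attach to each slice the layer of Lemma~\ref{lem:relax}, directed into the interval. Attach to the resulting slice $(f',\vartheta')$ the cone with vertex $(0,t_i)$. Its height is $d=|z_i-t_i|-\eta$. Since $|\partial_rf'|^2\le\frac12|\nabla f'|^2+C|\psi(f')||\nabla f'|$, its excess is at most
\[
dV(f')+\frac1{2d}\int|x|^2\bigl(|\partial_rf'|^2\dd x+\dd\vartheta'\bigr)\le\frac{m^2\rho(z_i)^2}{2|z_i-t_i|}+o(m^2).
\]
On the layers and cones, $|\gamma_{S'}|\le C\rho(z_i)+o(1)$ by \eqref{eq:hardy} and \eqref{eq:gamma}.

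If $t_1<t_2$, we may assume by density that $\tilde\gamma$ is a nonzero polynomial. On $(t_1,t_2)$ use the axis with multiplicity $k-1$, together with the map whose stereographic coordinate is
\[
\chi(x/\eta)\frac{\beta(z)}x,\qquad \beta=\frac{m\tilde\gamma}{\sqrt{8\pi\Lambda}}.
\]
Here $\chi$ is the cutoff from Lemma~\ref{lem:relax}. The flux is $4\pi k$ on both sides of each zero of $\beta$, so the result is a pair. It is thin, and $\gamma_{S'}\to\tilde\gamma$. Its excess per unit height is
\[
4\pi|\beta'|^2\bigl(\log(\eta/|\beta|)+O(1)\bigr)+O(|\beta|^2/\eta^2),
\]
whose integral is $\frac12m^2\int|\tilde\gamma'|^2+o(m^2)$. Substitution in \eqref{eq:almostmin} proves (ii).

\emph{Comparison with $M$.}
By (E2) there is an admissible $v'$ on $B$ with $v'-\hat v=o(m)$ in $C^1$. The upper bound in (iii) follows from \eqref{eq:hardy}, \eqref{eq:transport} and \eqref{eq:frame}.

For the lower bounds we may assume $\norm{u-w}_{L^2(B)}=O(m)$. Then $w-\hat v=O(m)$ in $C^1(\frac34B)$, by (E1). The tube $\{|x|\le\eta,\ |z-t|\le2r/3\}$ has volume $o(1)$, so on it we may replace $w$ by $\hat v$ with an error $o(m)$. Now use \eqref{eq:frame} and \eqref{eq:gamma}.
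\end{proof}

\subsection{The limit problem}

\begin{lemma}\label{lem:limit}
In Proposition~\ref{prop:blow}, the following hold.
\begin{enumerate}
\item Suppose $\alpha=0$. If $\rho(0)=0$, then $W(0,r)$ is independent of $r$. If $\rho$ has two zeros, then $W=0$.
\item If $\Theta_{T_j}(0)>0$, then $-\gamma''=\alpha$ between any two zeros of $\rho$.
\item If $L=8$, then $W(0,4)\le C(W(0,\frac12)+\norm\alpha_\infty)$.
\end{enumerate}
\end{lemma}
\begin{proof}
At a zero $t$ of $\rho$ we have $\rho(z)^2=o(|z-t|)$, because $\rho\in W^{1,2}$. If $\alpha=0$, take $t_1=t_2=t$ and let $z_1\uparrow t$. This gives
\[
\nu([t,z])\le\frac{\rho(z)^2}{2(z-t)}\le\frac12\int_t^z\rho'^2\le\nu([t,z]).
\]
So $\rho$ is linear to the right of $t$, and $\nu=\frac12\rho'^2\dd z$ there. The same holds to the left. This proves (i).

For (ii), let $t_1,t_2$ be the zeros and let $z_i\to t_i$. We find that $\gamma$ minimizes $\int(\frac12|\gamma'|^2-\alpha\cdot\gamma)$ in $W^{1,2}_0(t_1,t_2)$.

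For (iii), put $w=W(0,\frac12)+\norm\alpha_\infty$. Then $\rho\le Cw$ on $[-\frac12,\frac12]$. Let $\bar\rho=\rho(z_2)$ be the maximum on $[\frac12,5]$, and take $z_1=-\frac12$ and $t_1=t_2=0$. We get
\[
(\bar\rho-\rho(\tfrac12))^2\le2(z_2-\tfrac12)\,\nu([z_1,z_2])\le\tfrac9{10}\bar\rho^2+Cw(w+\bar\rho).
\]
Hence $\bar\rho\le Cw$, and likewise on the left. The choice $z_1=-4$, $z_2=4$ now bounds $\nu([-4,4])$.
\end{proof}

\begin{corollary}\label{cor:propagate}
There is $C_1$ such that for each $\ep>0$ there is $\delta>0$ with the following property. Let $T$ be minimizing in $B_8$ with $\mu_T(B_8)\le128\pi$. Let $v$ be harmonic on $B_8$ with $|\nabla v|\le\delta$, let $\Lambda\ge1/\delta$, and put $y=\Lambda^{-1/2}\sup_{Z\cap B_8}|\psi(v)|$. If $m=M(v,B_8)+y\le e^{-\Lambda}$, then
\[
M(B_4)\le C_1\bigl(M(B_1)+y\bigr)+\ep m.
\]
\end{corollary}
\begin{proof}
Otherwise apply Proposition~\ref{prop:blow} to counterexamples with $\delta_j\to0$. Since $\log(1/m_j)\ge\Lambda_j$, we have $\norm\alpha_\infty\le C\liminf y_j/m_j$. Proposition~\ref{prop:blow}(iii) and Lemma~\ref{lem:limit}(iii) give a contradiction if $C_1$ is a large universal constant.
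\end{proof}

\section{The continuation theorem}\label{sec:cont}
In this section we prove Theorem~\ref{thm:cont}. Work in a neighborhood of $X_0$ in which $\mu_T(B_r(X))<16\pi r$ for all small $r$. By Lemma~\ref{lem:cone}, the density there is $0$ or $8\pi$. Put $K=\{\Theta_T=8\pi\}$. If $X_0$ is not an accumulation point of $K$, alternative (i) follows from \eqref{eq:epsreg}. So assume that $X_0\in K$ is an accumulation point.

For an oriented line $Z$ through $X$, take $X$ as origin. Let $\fm(X,Z,r)$ be the infimum of the numbers $m\in(0,\frac13]$ for which there is an admissible $v$ on $B_r(X)$ with
\[
M(v,B_r(X))\le m,\qquad r\sup_{z\in\C,\ |z|<c_0r}|\psi(v)(0,z)|\le\phi(m).
\]
Put $\fm=\frac13$ if there is no such $m$. Alternative (ii) follows from two propositions.

\begin{proposition}\label{prop:flat}
There is an oriented line $Z\ni X_0$ such that $\fm(X_0,Z,r)=O(r^l)$ for every $l$.
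\end{proposition}

\begin{proposition}\label{prop:ucp}
For such a line $Z$, alternative \textup{(ii)} of Theorem~\ref{thm:cont} holds.
\end{proposition}

\subsection{The order of vanishing}
The function $\phi$ is increasing on $(0,\frac13]$. It satisfies $\phi(m)\ge m$, and $C\phi(m)\le\phi(C^2m)$ when $C\ge1$ and $C^2m\le\frac13$. Restriction to a smaller ball gives
\begin{equation}\label{eq:restrict}
\fm(X,Z,r)\le(R/r)^{3/2}\fm(X,Z,R)\qquad(r\le R).
\end{equation}
If $Z,Z'$ pass through $X\in K$ at an angle $\delta\le\pi/2$, then
\begin{equation}\label{eq:tilt}
\fm(X,Z',r)\le C\bigl(\fm(X,Z,r)+\delta\bigr),\qquad \delta\le C\bigl(\fm(X,Z,r)+\fm(X,Z',r)\bigr).
\end{equation}
The first inequality follows from the energy bound, using the same $v$ for both lines. For the second, take $X=0$ and use (E1) to compare the two admissible maps. The squared distances from a point $X'$ to $Z$ and $Z'$ add up to at least $c\delta^2|X'|^2$. Since $\mu_T(B_{r/2}\setminus B_{r/8})\ge2\pi r$ and $\kappa_0$ is small, the last two terms of $M$ bound $\delta$.

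\begin{lemma}\label{lem:entire}
Let $X_j\in K$, $X_j\to X_0$, $r_j\to0$, and $Z_j\ni X_j$. Put $\fm_j(r)=\fm(X_j,Z_j,rr_j)$. Along a subsequence, the following hold.
\begin{enumerate}
\item If $\inf_r\limsup_j\fm_j(r)=0$, then $\fm_j(r)\to0$ for all $r$.
\item Suppose $m_j\to0$ and $\limsup_j\fm_j(r)/m_j\le\omega(r)<\infty$ for all $r$. Then Proposition~\ref{prop:blow} applies to the rescaled pairs for every $L$. The components of $\alpha$ extend to entire functions independent of $L$, and
\[
\sup_{|z|<c_0r}|\alpha|\le C\omega(r)/r,\qquad W(0,r)\le C\omega(2r)\quad(2r<L).
\]
If $\alpha=0$, then $\limsup_j\fm_j(r)/m_j\le CW(0,r)$ for $r<L$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\mu$ be the limit cone of Lemma~\ref{lem:cone}. Suppose $\limsup\fm_j(r)<\ep<\frac13$. On $B_{\theta r}$, the scale-invariant excess and the scale-invariant integral of $|x|^2$ against the energy are then at most $C\theta^{-3}\ep^2+C\theta^2$. In (i), $\ep$ and $\theta$ are arbitrary. So $\mu$ is supported on the axis, and Lemma~\ref{lem:line} applies with $k=1$. The rescaled maps tend to a constant in $L^2_{\rm loc}$, and the excess tends to zero. This constant map shows that $\fm_j(r)\to0$.

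In (ii), choose admissible maps $v_{j,r}$ that realize $\fm_j(r)$ up to $o(m_j)$. By the proof of (i), they tend locally to a constant, which we rotate to $p$. By (E1), the functions $\psi(v_{j,r})(0,\cdot)$ for two values of $r$ differ by $O(m_j)=o(\phi(m_j))$ on the smaller complex disk. Montel's theorem gives the entire limit and its bound. Apply Proposition~\ref{prop:blow} with $v_j=v_{j,2L/c_0}$. The remaining assertions follow from part (iii) of that proposition and from (E1).
\end{proof}

\begin{lemma}\label{lem:max}
For each $\tau\in(-1,\infty)\setminus\Z$ there are $C_\tau,r_\tau>0$ such that, for $X\in K\cap B_{r_\tau}(X_0)$, every $Z\ni X$, and $0<s\le r\le R\le r_\tau$,
\[
r^{-\tau}\fm(X,Z,r)\le C_\tau\bigl(s^{-\tau}\fm(X,Z,s)+R^{-\tau}\fm(X,Z,R)\bigr).
\]
\end{lemma}
\begin{proof}
Take counterexamples with $C_\tau=j$ and $r_\tau=1/j$. Choose $r_j\in[s_j,R_j]$ at which $r^{-\tau}\fm$ is at least half its supremum on this interval, and put $m_j=\fm_j(1)$. By \eqref{eq:restrict}, $R_j/r_j\to\infty$, and
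\[
\limsup_j\fm_j(r)/m_j\le2r^\tau\qquad\text{for all }r>0.
\]
For radii below $s_j/r_j$, this uses \eqref{eq:restrict} and $\fm_j(s_j/r_j)=o(m_j)$. Since $\tau\ne0$, Lemma~\ref{lem:entire}(i) gives $m_j\to0$.

In Lemma~\ref{lem:entire}(ii) we have $|\alpha|\le C|z|^{\tau-1}$ on $\C$. As $\tau\notin\Z$, this forces $\alpha=0$. Next, $W(0,r)\le Cr^\tau$ with $\tau>-1$ forces $\rho(0)=0$. By Lemma~\ref{lem:limit}(i),
\[
1\le CW(0,1)=CW(0,r)\le Cr^\tau\qquad(0<r<L/2),
\]
with $C$ independent of $L$. This is impossible.
\end{proof}

Take $\tau=-\frac12$ and let $s\downarrow0$. We obtain $\fm(X,Z,r)\le C(R/r)^{1/2}\fm(X,Z,R)$. With Proposition~\ref{prop:blow}(iii), this has the following consequence in Lemma~\ref{lem:entire}(ii):
\begin{equation}\label{eq:persist}
\text{if $(0,t)$ belongs to every rescaling of $K$, then $\rho(t)=0$.}
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:flat}]
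Choose $X_j\in K\setminus\{X_0\}$ tending to $X_0$, and put $s_j=|X_j-X_0|$. Let $Z_j$ be the line through the two points. We omit the center $X_0$ from $\fm$.

At scale $s_j$, the limit measure is a cone about both points, by Lemma~\ref{lem:cone}. It is therefore invariant under translation along the line, and its transverse factor is invariant under dilation. So it is supported on the line. By Lemma~\ref{lem:line}, we can orient $Z_j$ so that $\fm(Z_j,s_j)\to0$. Pass to a subsequence with $Z_j\to Z$.

\emph{A first decay estimate.} Suppose $s_j^{-1/2}\fm(Z_j,s_j)\to\infty$ along a subsequence. By Lemma~\ref{lem:max}, Lemma~\ref{lem:entire}(ii) applies at scale $s_j$, with $m_j=\fm(Z_j,s_j)$ and $\omega(r)=Cr^{1/2}$ for $r\ge1$. Thus $\alpha=0$. By \eqref{eq:persist}, $\rho$ has two zeros. So $W=0$, which contradicts $\fm_j(1)=m_j$.

Lemma~\ref{lem:max} now gives $\fm(Z_j,r)\le Cr^{1/2}$ for $s_j\le r\le r_{1/2}$. By \eqref{eq:tilt}, $\fm(Z,r)=O(r^{1/2})$.

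\emph{The order is infinite.} Suppose $\tau_*=\sup\{\tau:\fm(Z,r)=O(r^\tau)\}$ is finite. Choose nonintegers $0<\tau_1<\tau_*<\tau_2<\tau_1+1$. Then $s^{-\tau_1}\fm(Z,s)\to0$ as $s\downarrow0$. By Lemma~\ref{lem:max}, $s^{-\tau_2}\fm(Z,s)\to\infty$. With $\bar m_j=\fm(Z,s_j)>0$, the same lemma gives, for each $r$ and large $j$,
\begin{equation}\label{eq:orders}
\fm(Z,rs_j)\le C\bar m_j\max(r^{\tau_1},r^{\tau_2}).
\end{equation}

Let $\delta_j$ be the angle between $Z_j$ and $Z$, and put $m_j=\bar m_j+\delta_j$. By \eqref{eq:tilt}, Lemma~\ref{lem:entire}(ii) applies along $Z_j$ with $\omega(r)=Cr^{\tau_2}$ for $r\ge1$. Hence $\alpha$ is zero or a polynomial of degree at most $\tau_2-1$. By \eqref{eq:persist}, $\rho$ vanishes at $0$ and at one of the points $\pm1$. Between them, Lemma~\ref{lem:limit}(ii) shows that $\gamma$ is a polynomial of degree at most $\tau_2+1$.

The term $\int|u-v|^2$ in $M$ does not depend on the line. So \eqref{eq:orders} and Proposition~\ref{prop:blow}(iii) give $\int_{-r}^r|\gamma|^2\le Cr^{3+2\tau_1}$ for small $r$. The polynomial thus vanishes at $0$ to order at least $\tau_1+1$, and must be a monomial. It has a second zero, so it vanishes identically. Therefore $\alpha=0$ and $W=0$.

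It follows that $\fm(Z_j,rs_j)=o(m_j)$ for each $r\le1$. By \eqref{eq:tilt} and \eqref{eq:orders}, $\delta_j\le Cr^{\tau_1}\bar m_j+o(m_j)$ for each $r\le1$, so $\delta_j=o(m_j)$. The first inequality in \eqref{eq:tilt} then gives $\bar m_j=o(m_j)$. This is a contradiction.
\end{proof}

\subsection{A weighted estimate}
Take $X_0=0$. For a function $h$ on $\R^3$, put
\[
\norm h_s^2=\int_{\R^3}|h|^2|X|^{-2s-3}\dd X.
\]
The point of the next lemma is that a source in a narrow cone about $Z$ acts on that cone with only a logarithmic loss.

\begin{lemma}\label{lem:carleman}
Fix $b\ge1$, and let $\Gamma=\{|x|\le20b|z|/n\}$ with $n$ large. Let $s\in\Z+\frac12$ and $n/2\le s\le2n$. Suppose $\norm{\nabla^lh}_{s-l}<\infty$ for $l\le2$, and $\Delta h=F_1+F_2$ with $F_1$ supported in $\Gamma$. Then
\[
n^{1/2}\norm h_s+n^{-1/2}\norm{\nabla h}_{s-1}+\frac n{\sqrt{\log n}}\norm{1_\Gamma h}_s\le C_b\Bigl(\frac{\sqrt{\log n}}n\norm{F_1}_{s-2}+n^{-1/2}\norm{F_2}_{s-2}\Bigr).
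\]
\end{lemma}
\begin{proof}
Take the Fourier transform of $|X|^{-s}h$ in $\log|X|$. Let $\hat h_l(\xi)$ be its component in the spherical harmonics of degree $l$. The operator $|X|^2\Delta$ acts by the symbol
\[
\lambda=(i\xi+s-l)(i\xi+s+l+1).
\]
Put $[h]^2=\sum_l\int|\lambda|\,\norm{\hat h_l}_{L^2(\sph)}^2\dd\xi$. Since $|s-l|\ge\frac12$, we have $(n+|\xi|+l)^2\le Cn|\lambda|$. So the first two terms on the left are at most $C[h]$.

For $l>4n$ we have $|\lambda|\ge cn^2$. For $l\le4n$, use
\[
\norm{\hat h_l}_{L^\infty}\le C\sqrt{2l+1}\,\norm{\hat h_l}_{L^2},\qquad \sum_{l\le4n}\frac{2l+1}{|\lambda|}\le C\log n.
\]
The link of $\Gamma$ has area at most $C_bn^{-2}$. Hence the third term is at most $C_b[h]$.

Finally, pair $|X|^2\Delta h$ with the function $k$ defined by $\hat k_l=\hat h_l\lambda/|\lambda|$. The result is $[h]^2$, and $[k]=[h]$. The bounds just proved, applied to $k$, show that $[h]$ is at most the right side.
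\end{proof}

\subsection{Proof of Proposition~\ref{prop:ucp}}
\begin{proof}
Let $v_r$ be admissible maps that exhibit $\fm(0,Z,r)=O(r^l)$ for all $l$. By (E1), $v_r-v_{2r}$ is $O(r^l)$ on $B_{r/2}$ for all $l$, together with its derivatives. So the Taylor series of $v_r$ at $0$ converge coefficientwise to a formal series $\sum P_j$, with $P_j$ homogeneous of degree $j$. This series formally satisfies
\begin{equation}\label{eq:formal}
|P|^2=1,\qquad \Delta P+|\nabla P|^2P=0,\qquad \psi(P)|_Z=0.
\end{equation}
Its partial sums $P^{(n)}=\sum_{j<n}P_j$ satisfy $M(P^{(n)},B_r)=O(r^n)$.

For a homogeneous polynomial, let $\norm\cdot$ denote the supremum on the unit sphere. Bernstein's inequality gives $\norm{\nabla P_j}\le Cj\norm{P_j}$. Consider the statement
\begin{equation}\tag{$H_{n,\varrho,\kappa}$}
M(P^{(n)},B_r)\le(r/\varrho)^{n-1/2}\ \text{ for }r\le\varrho,\qquad \sum_{1\le j<n}j^2\norm{P_j}\varrho^j\le\kappa.
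\end{equation}
For given $n$ and $\kappa$, it holds when $\varrho$ is small. We claim that, for $n$ large and $\kappa$ small,
\begin{equation}\label{eq:claim}
H_{n,\varrho,\kappa}\ \Longrightarrow\ H_{n',\varrho',\kappa+1/n},\qquad n'=\lfloor3n/2\rfloor,\quad \varrho'=(1-n^{-1/4})^2\varrho.
\end{equation}
Under iteration, $\kappa$ stays small and the radii decrease to some $\varrho_\infty>0$. The series then converges in $C^2(B_{\varrho_\infty})$ to a map $P^\infty$ with $M(P^\infty,B_r)=0$ for $r<\varrho_\infty$. Thus $u=P^\infty$ is a classical solution, hence analytic, and $\psi(u)=0$ on $Z$. The measure $\ell$ is divergence free, supported on $Z$, and positively oriented. The density gives multiplicity one. It remains to prove \eqref{eq:claim}.

Rescale so that $(1-n^{-1/4})\varrho=1$. Put $P=P^{(n)}$ and $\tau=n'-\frac12$. We write $\ep_n$ for any quantity bounded by $Cn^C\exp(-n^{3/4})$.

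Insert $P$ in the three identities \eqref{eq:formal}. The errors are polynomials whose terms have degree at least $n$, $n-2$ and $n-1$, respectively. By the second condition in $H_{n,\varrho,\kappa}$, the norms of these terms add up to at most $C\varrho^{2-n}\le\ep_n$.

\emph{Erasing the bubbles.}
Let $b\ge100$ be a constant to be fixed. On each half of $Z$, take points and balls
\[
z_i=\pm\Bigl(1+\frac b{100n}\Bigr)^i,\qquad r_i=\frac{b|z_i|}n,\qquad B^i=B_{r_i}((0,z_i)),\qquad i\le10^4.
\]
Sums over $i$ include both halves. Put $m_i=M(B^i)$, attained by $v_i$, and $\bar m_i=\sum_{|j-i|\le2000}m_j$. The induction hypothesis and (E2), applied to $\Pi(P)$, give $m_i\le\ep_n|z_i|^{n-1/2}$. Where $|x|\ge|X|/n$, the same hypothesis and \eqref{eq:epsreg} show that $\ell=0$ and that $u$ is smooth.

Take a partition of unity $\theta_i$ supported in $\frac14B^i$, with $\sum\theta_i=1$ on $\bigcup\frac18B^i$. Define
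\[
\tilde v=\Pi\Bigl(\sum\theta_iv_i+\bigl(1-\sum\theta_i\bigr)u\Bigr),\qquad t=\Delta\tilde v+|\nabla\tilde v|^2\tilde v.
\]
The tension $t$ is supported in the cone $\Gamma$ of Lemma~\ref{lem:carleman}. By (E1) and (E3), for $i\le0$,
\begin{equation}\label{eq:erase}
r_i^2\sup_{8B^i}|t|+M(\tilde v,8B^i)\le C\bar m_i.
\end{equation}
Interior estimates on balls of radius comparable to $|X|/n$ give
\begin{equation}\label{eq:apriori}
|\nabla^l(\tilde v-P)|\le\ep_n|X|^{n-1/2-l}\qquad(l\le2,\ |X|\le1+10b/n).
\end{equation}
The same argument with longer partial sums, for fixed $n$, shows that $m_i$ and $t$ vanish to infinite order at $0$. It also shows that $\tilde v$ has the asymptotic expansion $\sum P_j$, together with two derivatives.

\emph{The width is controlled by $\psi$ on the axis.}
Put $y_i=r_i\sup_{Z\cap8B^i}|\psi(\tilde v)|$, so that $y_i\le\ep_n$. Consider the finite sums
\[
\mathsf S^2=\sum_{i\le0}m_i^2|z_i|^{-2\tau},\qquad \mathsf Y^2=\sum_{i\le0}y_i^2|z_i|^{-2\tau}.
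\]
By (E2) and \eqref{eq:erase}, there is an admissible map on $8B^i$ within $C\bar m_i$ of $\tilde v$. Apply Corollary~\ref{cor:propagate} to it, with $\Lambda=n^{3/4}/2$. Since $B^{i+1}\subset4B^i$, for any fixed $\ep$ and large $n$ we get
\[
m_{i+1}\le C_2m_i+Cn^{-3/8}(y_i+\bar m_i)+C\ep\bar m_i,
\]
where $C_2$ does not depend on $b$ or $\ep$. We have $(|z_i|/|z_{i+1}|)^\tau\le e^{-b/100}$. Fix $b$ with $C_2e^{-b/100}\le\frac14$, and then fix $\ep$ small. Taking weighted $\ell^2$ norms and absorbing gives
\begin{equation}\label{eq:SY}
\mathsf S\le Cn^{-3/8}\mathsf Y+\ep_n.
\end{equation}

\emph{The Taylor remainders.}
Let $\chi$ be a cutoff supported in $B_1$ and equal to one on $B_{1-1/n}$. Put $g=\chi(\tilde v-P)$. For half-integers $s\le\tau$, put
\[
g_s=g-\sum_{n\le j<s}P_j\quad\text{on }\R^3.
\]
Write the linearization of $|\nabla v|^2v$ at $P$ as $\sum_j(\beta_j\cdot\nabla+\beta_j')$, with coefficients homogeneous of degree $j$. Then $\sum(\norm{\beta_j}+\norm{\beta_j'})\le C\kappa$.

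Subtract the equations for $\tilde v$ and $P$, apply the cutoff, and remove the Taylor polynomial of degree less than $s-2$ from each term. For $n-\frac12\le s\le\tau$ this gives
\begin{equation}\label{eq:remainder}
\Delta g_s=\chi t-\sum_j\bigl(\beta_j\cdot\nabla g_{s-1-j}+\beta_j'g_{s-2-j}\bigr)+F_s,
\end{equation}
where
\[
|F_s|\le\ep_n|X|^{s-2}\min(|X|,|X|^{-1})^{1/2}.
\]
Here $F_s$ collects the remainder of the error in the equation for $P$, the derivatives of $\chi$, and the terms at least quadratic in $\tilde v-P$. The last two are at most $\ep_n|X|^{2n-3}$, by \eqref{eq:apriori}. For $s<n-\frac12$ we have $g_s=g$, and \eqref{eq:apriori} bounds all the norms below by $\ep_n$.

Let $\mathsf H$ be the maximum, over $n-\frac12\le s\le\tau$, of the left side of Lemma~\ref{lem:carleman} for $h=g_s$. By \eqref{eq:erase}, $\norm{\chi t}_{s-2}\le Cn^{1/2}\mathsf S+\ep_n$. The sum in \eqref{eq:remainder} has norm at most $C\kappa n^{1/2}\mathsf H+\ep_n$. For small $\kappa$, the lemma yields
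\begin{equation}\label{eq:H}
\mathsf H\le Cn^{-1/2}\sqrt{\log n}\;\mathsf S+\ep_n.
\end{equation}

\emph{Restriction to the axis.}
Put $h^*(X)=\sup_{B_{|X|/n}(X)}(|h|+n^{-1}|X||\nabla h|)$ and $\mathsf H^*=\max_s\norm{g_s^*}_s$. By the interior gradient estimate, $h^*(X)$ is bounded by a constant times the root mean square of $h$ on $B_{2|X|/n}(X)$, plus $Cn^{-2}|X|^2\sup|\Delta h|$ on that ball. The weights vary by bounded factors on these balls. For $h=g_s$, equation \eqref{eq:remainder} shows that the second term has norm at most $Cn^{-3/2}\mathsf S+Cn^{-1}\mathsf H^*+\ep_n$. Hence
\begin{equation}\label{eq:Hstar}
\mathsf H^*\le Cn^{-1/2}\mathsf H+Cn^{-3/2}\mathsf S+\ep_n.
\end{equation}
On the cone $\Gamma'$ with half the aperture of $\Gamma$, the same estimate and \eqref{eq:H} give
\begin{equation}\label{eq:coneest}
\norm{1_{\Gamma'}g_s^*}_s\le C\frac{\sqrt{\log n}}n\mathsf H+Cn^{-3/2}\mathsf S+Cn^{-1}\mathsf H^*+\ep_n\le Cn^{-3/2}(\log n)\mathsf S+\ep_n.
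\end{equation}

By \eqref{eq:formal}, $\psi(\tilde v)|_Z$ has zero Taylor series. So it equals its own Taylor remainder of order $\tau-1$. On $Z\cap B_{1-1/n}$ this reads
\[
\psi(\tilde v)=\partial_1g_\tau+\sum_{j<n}\bigl(P_j\times\partial_2g_{\tau-j}+g_{\tau-j}\times\partial_2P_j\bigr)+O(\ep_n|z|^{\tau-1/2}).
\]
A ball of radius $|X|/n$ has volume comparable to $n^{-3}|X|^3$. The balls near $|z|=1$ contribute at most $\ep_n$. Therefore \eqref{eq:coneest} gives
\begin{equation}\label{eq:YS}
\mathsf Y\le Cn^{3/2}\max_s\norm{1_{\Gamma'}g_s^*}_s+\ep_n\le C(\log n)\mathsf S+\ep_n.
\end{equation}

\emph{Conclusion.}
Since $n^{-3/8}\log n\to0$, inequalities \eqref{eq:SY} and \eqref{eq:YS} give $\mathsf S\le\ep_n$. By \eqref{eq:H} and \eqref{eq:Hstar},
\[
|g_s|+|X||\nabla g_s|\le\ep_n|X|^s\qquad(n-\tfrac12\le s\le\tau).
\]
For $n\le j<n'$ we have $P_j=g_{j-1/2}-g_{j+1/2}$, so $\norm{P_j}\le\ep_n$. On $B_{1-1/n}$ we have $\tilde v-P^{(n')}=g_\tau$. Summing \eqref{eq:erase} over the balls that meet $B_r$ gives
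\[
M(P^{(n')},B_r)\le\ep_nr^\tau\qquad(r\le1-1/n).
\]
For large $n$, these two bounds imply \eqref{eq:claim}.
\end{proof}

This completes the proof of Theorem~\ref{thm:cont}.

\section{Proof of the main results}\label{sec:main}
We iterate Proposition~\ref{prop:step}, and apply Theorem~\ref{thm:cont} to a minimizer of the limiting problem.

\subsection{The map on the three-ball}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $(\cU_n,\cV_n)$ enumerate the couples in which $\cU_n$ is a rational ball meeting $\partial\BB$ and $\cV_n$ belongs to a countable base of nonempty open subsets of $\sph\setminus\{p\}$. Let $\mathcal O_n\subset\mathcal A\times\Sigma$ be the set of parameters all of whose minimizers satisfy
\[
|\{X\in\cU_n:f(X)\in\cV_n\}|>0,\qquad \Theta_S^*<16\pi\ \text{ on }\{|X|\le1-1/n\}.
\]
By Lemmas~\ref{lem:compact} and~\ref{lem:usc}, $\mathcal O_n$ is open.

The only minimizer for $(0,0)$ is $(p,0)$. By the same lemmas, $(A_0,0)$ is good whenever $A_0$ is small and $e^{A_0}p$ is not constant on $\partial\BB$. We may also assume $\cG(A_0,0)<\ep$.

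Proposition~\ref{prop:step} gives good parameters $(A_n,\sigma_n)\in\mathcal O_n$, each as close to the preceding one as we wish. Choose the steps so small that the lengths of the chords are summable and the sequence converges to a point $(A,\sigma)\in\bigcap_n\mathcal O_n$ with $\cG(A,\sigma)<\ep$.

Let $(f,\ell)$ be an integral minimizer for $(A,\sigma)$, and put $u=e^Af$. Its trace is the analytic map $\varphi=e^Ap$, which is as close to $p$ as we wish. Also $E(u)<\ep$.

The pair $(u,\ell)$ is minimizing in $\BB$, with density less than $16\pi$ everywhere. So $u$ is weakly harmonic, and Theorem~\ref{thm:cont} shows that it is analytic outside a discrete set. The theorem also shows that, near each point of $\BB$, the measure $\ell$ is zero or is a straight line of constant multiplicity. Hence $\Div(\vec\ell\otimes\vec\ell\,|\ell|)=0$ in $\BB$. By \eqref{eq:stress},
\[
\Div\bigl(|\nabla u|^2I-2(\nabla u)^T\nabla u\bigr)=0\quad\text{in }\mathcal D'(\BB).
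\]
Thus $u$ is stationary.

Finally, $f=p$ outside $\BB$, and $(A,\sigma)$ lies in every $\mathcal O_n$. So the essential range of $f$ on $\BB\cap B_r(Y)$ is $\sph$ for all $Y\in\partial\BB$ and $r>0$. Since $e^A$ is continuous and $r$ is arbitrary, the same holds for $u$.
\end{proof}

\subsection{Higher dimensions}
\begin{proof}[Proof of Corollary~\ref{cor:main}]
Extend $u$ independently of the torus variables, and include $\sph$ in $\mathbb S^d$ as a great sphere. The energy is finite and the trace is analytic. Integrating a test field over the torus reduces both the weak equation and the stationarity identity to those of $u$. Every point of $\partial\BB\times\mathbb T^{n-3}$ is an essential discontinuity, by Theorem~\ref{thm:main}(iii).
\end{proof}

\end{document}
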